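\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{known}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\A{\mathbb A}
\def\U{\mathbb U}
\def\D{\mathbb D}
\def\KK{\mathbb K}
\DeclareMathOperator{\preper}{Preper}
\DeclareMathOperator{\Bif}{Bif}
\DeclareMathOperator{\rk}{rk}

\title{Unlikely intersections for three polynomial dynamical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider three families of polynomials, each with a marked point, parametrized by a curve over a number field. Suppose that at infinitely many parameters one marked point is preperiodic while the other two are dynamically related. We prove that two of the three pairs are then entangled, under two conditions on the first pair which hold for critical points. Consequently, on any curve over $\bar\Q$ in the moduli space of polynomials of any degree, the number of independent critical orbits drops by at most one at all but finitely many parameters where an active critical point becomes preperiodic. This statement of Zilber--Pink type contains the dynamical Andr\'e--Oort theorem of Favre and Gauthier.
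\end{abstract}

\maketitle

\section*{Introduction}

This article deals with unlikely intersections along curves in the moduli space of polynomials of degree $d\ge2$.

In this space, subvarieties cut out by relations between critical orbits behave like the special subvarieties of a Shimura variety, the special points being the post-critically finite (PCF) polynomials. The dynamical Andr\'e--Oort conjecture of Baker and DeMarco \cite{BD1,BD2} describes the subvarieties in which special points are Zariski dense. Favre and Gauthier \cite{FG} proved it for curves. Ji and Xie extended it to curves of rational maps \cite{JX1}, and recently to all dimensions \cite{JX2}.

The Zilber--Pink principle predicts more. A curve on which no critical relation holds should meet the union of all special subvarieties of codimension two in a finite set; compare \cite{HP} for products of modular curves. For curves over $\bar\Q$, we prove this in every degree for the special subvarieties on which some critical point is preperiodic.

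\subsection*{Polynomial dynamical pairs}
We use the vocabulary of \cite{FG}. A \emph{dynamical pair} $(P,a)$ is a family of polynomials $P_t$ of degree $d\ge2$, parametrized by an irreducible affine curve $C$, together with a regular function $a$ on $C$. We write $\preper(P,a)$ for the set of $t$ such that $a(t)$ is preperiodic under $P_t$. The pair is \emph{active} when this set is infinite and different from $C$. It is \emph{non-integrable} when the general $P_t$ is conjugate neither to $z^d$ nor to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. Two active pairs are \emph{entangled} when they have infinitely many preperiodic parameters in common.

Over $\C$, let $g_{P,a}(t)=\lim d^{-n}\log^+|P_t^n(a(t))|$. The bifurcation locus $\Bif(P,a)$ is the boundary of $\{g_{P,a}>0\}$. It is a perfect set, and it is the support of $\mu_{P,a}=\Delta g_{P,a}$. Over a number field $\KK$, let $h_{P,a}(t)$ be the canonical height of $a(t)$ under $P_t$. The main theorem of \cite{FG} reads as follows.

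\begin{known}[{\cite[Theorem B and \S5.4.1]{FG}}]\label{t:FG}
For two active non-integrable pairs $(P,a)$ and $(Q,b)$ over $\KK$, the following are equivalent:
\begin{enumerate}
\item the pairs are entangled;
\item $h_{P,a}+h_{Q,b}$ tends to $0$ along a sequence of distinct points of $C(\bar\KK)$;
\item one has $\tau\circ P^N=R\circ\tau$, $\pi\circ Q^M=R\circ\pi$ and $\tau(P^r(a))=\pi(Q^s(b))$ for some families of non-constant polynomials $R,\tau,\pi$ and integers $N,M\ge1$, $r,s\ge0$.
\end{enumerate}
\end{known}

\subsection*{Unlikely intersections for three pairs}
Our aim is to replace one of the two preperiodicity conditions in Theorem \ref{t:FG} by an arbitrary dynamical relation. Given polynomials $f_1,f_2$, we say that two points $z_1,z_2$ are \emph{related} if the orbit of $(z_1,z_2)$ under $f_1^{N_1}\times f_2^{N_2}$ is not Zariski dense in $\A^2$ for some $N_1,N_2\ge1$. This happens if one of the points is preperiodic. It also happens if $f_1=f_2=f$ and $f^n(z_1)=f^m(z_2)$ for some $n,m$.

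We call a pair $(Q,b)$ \emph{proper} if the induced map from $C$ to the moduli space of pairs is proper. This holds for every active pair when $C=\A^1$. We call it \emph{nowhere real} if, for each embedding $\KK\subset\C$, no non-empty open subset of $\Bif(Q,b)$ lies in a smooth real curve. This holds whenever $b$ is a critical point (see \S\ref{s:moduli}).

\begin{main}\label{t:A}
Let $(P_1,a_1)$, $(P_2,a_2)$ and $(Q,b)$ be active non-integrable dynamical pairs, parametrized by the same curve $C$ and defined over a number field $\KK$. Suppose that $(Q,b)$ is proper and nowhere real. The following are equivalent:
\begin{enumerate}
\item $a_1(t)$ and $a_2(t)$ are related for infinitely many $t\in\preper(Q,b)$;
\item $a_1(t_j)$ and $a_2(t_j)$ are related along a sequence of distinct points $t_j\in C(\bar\KK)$ with $h_{Q,b}(t_j)\to0$;
\item two of the three pairs are entangled.
\end{enumerate}
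\end{main}

The difficulty comes from relations of the form $P_t^n(a(t))=P_t^n(a'(t))$ with $n$ unbounded, which we call \emph{collisions}. They make the canonical heights of $a(t)$ and $a'(t)$ equal, but need not make them small. So neither Theorem \ref{t:FG} nor the relative Bogomolov theorem of \cite{JX2} applies to them. Ghioca and Shadgar \cite{GS} treat two orbits passing through a prescribed point, a situation in which both heights do tend to zero. Collisions in our sense were studied by DeMarco, Ghioca, Krieger, Nguyen, Tucker and Ye \cite{D+}, who bound their height in some unicritical examples, and by Schmidt \cite{Sch}, who classifies the algebraic relations between points colliding with a given point under a fixed polynomial.

\subsection*{Curves in the moduli space of polynomials}
The \emph{rank} $\rk(f)$ of a polynomial is the largest number of non-preperiodic, pairwise unrelated critical points of $f$. Thus $f$ is PCF exactly when $\rk(f)=0$. Let $C$ be a closed irreducible curve in the space of monic centered polynomials of degree $d$ with marked critical points, and let $P$ be the corresponding family. We define $\rk(C)$ as the number of entanglement classes of active critical points. By Theorem \ref{t:FG}, it is the rank of the generic member of the family.

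\begin{main}\label{t:B}
Suppose that $C$ is defined over $\bar\Q$. There is $\varepsilon>0$ such that
\[\rk(P_t)\ge\rk(C)-1\]
for all but finitely many of the parameters $t\in C(\bar\Q)$ at which some active critical point has canonical height at most $\varepsilon$.
\end{main}

No further assumption is made on $d$ or on $C$. If $C$ contains infinitely many PCF parameters, we obtain $\rk(C)\le1$, which is the dynamical Andr\'e--Oort theorem of \cite{FG}. At the other extreme we obtain the following.

\begin{corollary}
Suppose that $C$ is defined over $\bar\Q$ and $\rk(C)=d-1$. There is an integer $k_0$ such that only finitely many parameters satisfy both $\rk(P_t)\le d-3$ and a relation $P_t^n(c)=P_t^m(c')$ between critical points with $|n-m|\ge k_0$. In particular, only finitely many parameters with $\rk(P_t)\le d-3$ have a preperiodic critical point.
\end{corollary}

\subsection*{Holomorphic rigidity}
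The analytic part of the proof compares two pairs whose bifurcation measures are not known to be proportional. Let $(Q,b)$ be a holomorphic pair of degree $\delta$. We call a parameter $t_0$ \emph{strongly prerepelling} if $b$ lands transversally at $t_0$ on a cycle whose period $l$ and multiplier $\lambda$ satisfy $|\lambda|>\delta^l$. We then set
\[\rho=\frac{l\log\delta}{\log|\lambda|}\in(0,1).\]

\begin{main}\label{t:C}
Let $(P,a)$ and $(Q,b)$ be holomorphic pairs parametrized by a disk. Suppose that $g_{P,a}$ vanishes on $\Bif(Q,b)$. Let $t_0$ be strongly prerepelling for $(Q,b)$, with $P_{t_0}$ non-integrable. Then either $a(t_0)$ is preperiodic, or $g_{P,a}(t)=o(|t-t_0|^\rho)$ as $t\to t_0$.
\end{main}

Theorem \ref{t:A} is proved by contradiction. After reducing to collisions of order $n_j$ at $t_j$, we show that the height of $a(t_j)$ is concentrated at finitely many non-Archimedean places. This forces $\deg(t_j)\ge c\,d^{n_j}$, so that the conjugates of $t_j$ make up a positive proportion of all collisions of that order. Jensen's formula then rules out the second alternative of Theorem \ref{t:C} for one of the two colliding points.

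The idea of bounding degrees from below through roots of unity and $p$-adic B\"ottcher coordinates comes from \cite{D+,Sch}. When $d$ is not a prime power, these roots of unity could have order much smaller than $d^{n_j}$. We find one of the right order by combining Runge's method with a property of the monodromy of $P^k$.

\subsection*{Open questions}
We have not been able to settle the following.
\begin{itemize}
\item[(Q1)] Does Theorem \ref{t:B} hold without the condition on the height? This is the full Zilber--Pink statement for curves. What remains is the case where all active critical points have height bounded away from zero, and there we have no equidistribution theorem.
\item[(Q2)] Can the two assumptions on $(Q,b)$ be removed from Theorem \ref{t:A}? They are used only to concentrate the height at finitely many non-Archimedean places.
\end{itemize}

\subsection*{Notations}
We write $\U_N$ for the group of $N$-th roots of unity and $h$ for the absolute logarithmic Weil height. Sums over the places $w$ of a number field $L$ always carry the weights $[L_w:\Q_w]/[L:\Q]$. For $t\in C(\bar\KK)$, we let $\mathsf O(t)$ be its Galois orbit over $\KK$ and $\deg(t)=\#\mathsf O(t)$. For a function $u$ defined near $0\in\C$, we set $\|u\|_r=\sup_{|t|\le r}|u(t)|$.

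\section{Heights of dynamical pairs}

In this section we collect local estimates and compute the limit of $h_{P,a}$ along a sequence which is small for another pair.

By a \emph{base change} we mean a finite extension of $\KK$ together with a finite surjective morphism of affine curves $C'\to C$. It does not affect activity, entanglement or properness. It does not affect being nowhere real either, since bifurcation loci are perfect. We therefore assume that $C$ is smooth and that all polynomials are monic and centered. Let $\bar C$ be the smooth completion of $C$. Then $(Q,b)$ is proper exactly when $b$ or a coefficient of $Q$ has a pole at each point of $\bar C\setminus C$.

\subsection{Local estimates}
Let $f\in L[z]$ be monic and centered of degree $d$, let $w$ be a place of $L$, and let $g_{f,w}$ be the Green function. Let $c_w$ be the logarithm of the largest absolute value of a coefficient of $f$, increased by $\log4$ if $w$ is Archimedean. The usual telescoping argument gives
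\begin{equation}\label{e:green}
\bigl|\,g_{f,w}(z)-\log^+|z|_w\bigr|\le2c_w .
\end{equation}

Suppose that $w$ is non-Archimedean. Then $g_{f,w}(z)=\log|z|_w$ as soon as $g_{f,w}(z)>c_w$. In the B\"ottcher coordinate $\varphi_f(z)=z+\sum_{j\ge1}\alpha_jz^{-j}$, the number $(2d)^{2j}\alpha_j$ is an integral polynomial of degree at most $j$ in the coefficients of $f$ \cite[\S2.4.1]{FG}. Hence $\varphi_f$ converges when $\log|z|_w>c_w-2\log|2d|_w$, and on that domain
\begin{equation}\label{e:bott}
|\varphi_f(z)-z|_w<1,\qquad \varphi_f(f(z))=\varphi_f(z)^d .
\end{equation}

\subsection{Small sequences}
An active pair $(P,a)$ determines a non-zero effective $\Q$-divisor $\mathsf D_{P,a}$ supported on $\bar C\setminus C$. The functions $g_{P,a,v}(t)=g_{P_t,v}(a(t))$ define a continuous semi-positive adelic metric on $\mathcal O(\mathsf D_{P,a})$. The resulting metrized bundle $\bar L_{P,a}$ has height function $h_{P,a}$ and self-intersection zero \cite[\S4.4]{FG}. In particular, $h_{P,a}$ is a Weil height attached to an ample divisor.

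Let $(Q,b)$ be active of degree $\delta$, and let $\nu_v$ be the probability measure proportional to $\Delta g_{Q,b,v}$. If $t_j$ are distinct and $h_{Q,b}(t_j)\to0$, then the orbits $\mathsf O(t_j)$ equidistribute towards $\nu_v$ at every place $v$ \cite{Y}. For a set $S$ of places of $\KK$, put
\[h^S_{P,a}(t)=\sum_{w\nmid S}g_{P_t,w}(a(t)),\]
where $w$ ranges over the places of $\KK(t)$ not lying above $S$.

\begin{proposition}\label{p:mass}
Let $(P,a)$ be active, let $(Q,b)$ be active and proper, and let $t_j$ be as above. Suppose that $g_{P,a,v}$ vanishes on the support of $\nu_v$ for each Archimedean $v$. Then for every $\eta>0$ there is a finite set $S$ of non-Archimedean places such that
\begin{equation}\label{e:mass}
\limsup_j h^S_{P,a}(t_j)\le\eta .
\end{equation}
\end{proposition}

\begin{proof}
The variational principle behind the equidistribution theorem \cite[\S6]{CT} gives $h_{P,a}(t_j)\to(\bar L_{P,a}\cdot\bar L_{Q,b})/\deg\mathsf D_{Q,b}$. Computing this intersection number with the section $1$ of $\mathcal O(\mathsf D_{P,a})$, we get
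\[\lim_j h_{P,a}(t_j)=\frac{h_{\bar L_{Q,b}}(\mathsf D_{P,a})}{\deg\mathsf D_{Q,b}}+\sum_v\int g_{P,a,v}\,d\nu_v .\]

We claim that every $\mathfrak c\in\bar C\setminus C$ has height zero for $\bar L_{Q,b}$. If $\mathfrak c$ lies in the support of $\mathsf D_{Q,b}$, choose $n$ such that $Q^n(b)$ has a pole at $\mathfrak c$ of higher order than all coefficients of $Q$. Then $\delta^ng_{Q,b,v}-\log|Q^n(b)|_v$ tends to $0$ at $\mathfrak c$ for every $v$. So the section $Q^n(b)$ of $\delta^n\bar L_{Q,b}$ has norm one at $\mathfrak c$ at all places. Suppose now that $\mathfrak c$ is outside the support. The continuity theorem of \cite[\S4.2.3]{FG} states that either the pair extends across $\mathfrak c$ with the same degree, up to conjugacy, or $g_{Q,b,v}$ tends to $0$ at $\mathfrak c$. Properness excludes the first case, so the section $1$ has norm one at $\mathfrak c$ at all places. This proves the claim.

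Thus $\lim h_{P,a}(t_j)$ is the sum of a series of non-negative terms, whose Archimedean terms vanish. Choose a finite set $S$ of non-Archimedean places such that the terms outside $S$ add up to at most $\eta$. Each $g_{P,a,v}$ is lower semicontinuous on $\bar C^{\rm an}_v$, so the lower limit of its averages over $\mathsf O(t_j)$ is at least $\int g_{P,a,v}\,d\nu_v$. Subtracting the places of $S$ yields \eqref{e:mass}.
\end{proof}

\section{Galois orbits of collisions}

We show here that collisions satisfying \eqref{e:mass} have Galois orbits of the largest possible order of magnitude.

\subsection{Branches at infinity of the collision curves}
Let $f$ be a monic centered polynomial of degree $d$ over an algebraically closed field of characteristic zero. The curve $f^k(x)=f^k(y)$ meets the line at infinity transversally, at $d^k$ smooth points given by $y/x=\xi$ with $\xi\in\U_{d^k}$. For an irreducible component $\Gamma$ of this curve, let $B(\Gamma)\subset\U_{d^k}$ be the set of slopes of its points at infinity.

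\begin{proposition}\label{p:branch}
Suppose that $f$ is non-integrable, that $k>\log_2(d+2)$, and that $\Gamma$ is not contained in $\{f^{k-1}(x)=f^{k-1}(y)\}$. Then $B(\Gamma)$ contains an element whose order is divisible by every prime factor of $d$.
\end{proposition}

\begin{proof}
We may work over $\C$. Write $N=d^k$ and $B=B(\Gamma)$. Near infinity, $\Gamma$ is the union of the curves $\varphi_f(y)=\xi\varphi_f(x)$ with $\xi\in B$. For $|\omega|$ large, identify $\U_N$ with a fiber of $f^k$ through $\alpha\mapsto\varphi_f^{-1}(\alpha\omega)$. The pairs of points of this fiber which lie on $\Gamma$ form the set
\[\mathcal O=\{(\alpha,\beta):\beta/\alpha\in B\}.\]
As $\Gamma$ is irreducible, $\mathcal O$ is a single orbit of the monodromy group $G$ of $f^k$.

Let $H$ be the subgroup generated by $B$. Its cosets are the connected components of the graph with edge set $\mathcal O$, so they are permuted by $G$. They therefore define a decomposition $f^k=f_1\circ f_2$ into polynomials, with $\deg f_2=\#H$ and $f_2(x)=f_2(y)$ on $\Gamma$. By a theorem of Zieve and M\"uller \cite[Theorem 1.4]{ZM}, one can write
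\[f_1=f^i\circ\hat f_1,\qquad f_2=\hat f_2\circ f^j,\qquad \hat f_1\circ\hat f_2=f^r,\qquad r\le\log_2(d+2).\]
Since $f^{k-i}=\hat f_1\circ f_2$, our assumption on $\Gamma$ forces $i=0$. Hence $j\ge1$ and $d$ divides $\#H$. So for each prime $\ell\mid d$, the set $B$ contains an element $\xi_\ell$ of order divisible by $\ell$.

To combine the primes we use a classical argument from the theory of Schur rings \cite[Chapter IV]{W}. Fix $\ell\mid d$. Choose a power $q$ of $\ell$ such that $\xi\mapsto\xi^q$ is the projection of $\U_N$ onto its subgroup of elements of order prime to $\ell$. The adjacency matrix $\mathsf A$ of $\mathcal O$ commutes with $G$. So does $\mathsf A^q$, whose entries are therefore constant on $\mathcal O$. In the group ring $\mathbb F_\ell[\U_N]$ we have $(\sum_{\xi\in B}[\xi])^q=\sum_{\xi\in B}[\xi^q]$. It follows that the class modulo $\ell$ of
\[n(\xi)=\#\{\xi'\in B:\ \xi'^{\,q}=\xi\}\]
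does not depend on $\xi\in B$. This class is zero, because $n(\xi_\ell)=0$.

If $\xi\in B$ has order prime to $\ell$, then $n(\xi)\ge1$, hence $n(\xi)\ge\ell$. So $B$ contains some $\xi'\ne\xi$ with $\xi'^{\,q}=\xi$, and the order of $\xi'$ is a multiple of $\ell$ times the order of $\xi$. An element of $B$ whose order has the largest number of prime factors thus has the required property.
\end{proof}

\subsection{A lower bound for the degree}
Let $P$ be a non-integrable family over $\KK$ with marked points $a,a'$. Set $x_n=P^n(a)$ and $y_n=P^n(a')$. A parameter $t$ is a \emph{collision of order $n\ge1$} if $x_n(t)=y_n(t)$ and $x_{n-1}(t)\ne y_{n-1}(t)$.

\begin{proposition}\label{p:degree}
Let $t_j\in C(\bar\KK)$ be collisions of order $n_j\to\infty$ and of bounded height, with $h_{P,a}(t_j)\ge\varepsilon>0$. Suppose that for every $\eta>0$, \eqref{e:mass} holds for some finite set $S$ of non-Archimedean places. Then there is $c>0$ such that $\deg(t_j)\ge c\,d^{n_j}$ along a subsequence.
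\end{proposition}

\begin{proof}
Fix $k>\log_2(d+2)$. A base change modifies degrees by a bounded factor. So we may assume that $\U_{d^k}\subset\KK$ and that the geometric components of $P^k(x)=P^k(y)$ are defined over $F=\KK(C)$. Write $n=n_j$, $L=\KK(t_j)$ and
\[X=x_{n-k}(t_j),\qquad Y=y_{n-k}(t_j).\]
Along a subsequence, $(X,Y)$ lies on the specialization of a fixed component $\Gamma$ which is not contained in $\{P^{k-1}(x)=P^{k-1}(y)\}$. Let $\xi\in B(\Gamma)$ be given by Proposition \ref{p:branch}.

We write $O_w(1)$ for non-negative quantities whose sum over the places $w$ of $L$ is bounded independently of $j$. As $t_j$ has bounded height, $\log^+|\phi(t_j)|_w=O_w(1)$ for each fixed $\phi\in F$. The constants $c_w$ attached to $P_{t_j}$ are also $O_w(1)$. By \eqref{e:green}, we have $h(X)\ge\varepsilon d^{n-k}-O(1)$.

\smallskip
\noindent\textbf{1.} We first find a place at which $(X,Y)$ is close to the branch $\xi$, following Runge's method. By Riemann--Roch on the projective closure of $\Gamma$, there is $\Phi\in F[x,y]$ whose restriction to $\Gamma$ is non-zero and vanishes at all points at infinity other than $\xi$. Choose an integer $E>\deg\Phi$. The function $x\,\Phi\cdot(y/x-\xi)^E$ is regular on the part of this closure lying in the chart with coordinates $1/x$, $y/x$. Hence there is a polynomial $\Psi$ over $F$ with
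\[x\,\Phi(x,y)\,(y/x-\xi)^E=\Psi(1/x,y/x)\quad\text{on }\Gamma .\]

The equation of $\Gamma$ has leading form $\prod_{\xi'\in B(\Gamma)}(y-\xi'x)$, so $\log|Y|_w\le\log^+|X|_w+O_w(1)$. Put
\[m_w=\min\bigl\{\log^+|X|_w,\ \log^+|Y/X-\xi|_w^{-1}\bigr\}.\]
We claim that
\begin{equation}\label{e:runge}
\log|\Phi(X,Y)|_w+\log^+|X|_w\le E\,m_w+O_w(1).
\end{equation}
When $m_w=\log^+|X|_w$, this follows from $E>\deg\Phi$. Otherwise $|X|_w>1$, and it follows from the identity above.

For $j$ large, $\Phi(X,Y)\ne0$. Indeed, otherwise $X$ would be a root of the specialization of a fixed non-zero resultant in $F[x]$, and would have bounded height. Summing \eqref{e:runge} and using the product formula, we get
\[\sum_wm_w\ge\frac{\varepsilon}{E}\,d^{n-k}-O(1).\]
On the other hand, with $g_w=g_{P_{t_j},w}(a(t_j))$, we have $m_w\le d^{n-k}g_w+2c_w$. Apply \eqref{e:mass} with $\eta=\varepsilon/2E$. The sum of the $m_w$ over the places above $S$ is then at least a positive multiple of $d^n$, whereas the sum of the $1+c_w$ over these places is bounded. Therefore there are constants $\gamma,\gamma'>0$ and, for each large $j$, a place $w$ above $S$ such that
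\[m_w\ge\gamma\,d^n(1+c_w),\qquad\text{and hence}\qquad g_w\ge\gamma'(1+c_w).\]

\smallskip
\noindent\textbf{2.} By the last inequality, there is an integer $i$, independent of $j$, such that $d^ig_w>c_w-2\log|2d|_w$. The Green function takes the value $d^ig_w$ at both $x_i(t_j)$ and $y_i(t_j)$, so these points lie in the domain of $\varphi=\varphi_{P_{t_j}}$. Set
\[\zeta=\varphi(y_i(t_j))/\varphi(x_i(t_j))\in L_w .\]
By \eqref{e:bott}, $\zeta^{d^{n-k-i}}=\varphi(Y)/\varphi(X)$. This is a $d^k$-th root of unity. It lies within $|X|_w^{-1}$ of $Y/X$, hence within $e^{-m_w}$ of $\xi$. Since $S$ is finite and $m_w\to\infty$, it equals $\xi$ for $j$ large.

By the choice of $\xi$, the order of $\zeta$ is divisible by $d^{n-k-i}$. For a fixed prime $p$, the degree $[\Q_p(\U_{d^m}):\Q_p]$ is at least a positive multiple of $d^m$. Thus $[L_w:\Q_p]$, and with it $\deg(t_j)$, is at least a positive multiple of $d^n$.
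\end{proof}

\section{Holomorphic pairs and proof of Theorem \ref{t:C}}

We rescale $g_{P,a}$ at a strongly prerepelling parameter. Because $\rho<1$, potential theory leaves only one possible limit up to a scalar. We then apply Levin's theorem on the symmetries of Julia sets.

\subsection{Strongly prerepelling parameters}
We recall two facts from \cite[\S4.1.2 and \S4.1.4]{FG}, which go back to Dujardin and to Tan Lei. First, transversally prerepelling parameters are dense in $\Bif(Q,b)$. Second, suppose that $Q^m(b)$ meets transversally at $t=0$ a repelling point of period $l$ and multiplier $\lambda$. Then
\begin{equation}\label{e:tan}
Q^{m+kl}(b)(\lambda^{-k}t)\longrightarrow\psi(t)
\end{equation}
uniformly near $0$, where $\psi$ is an entire function with $\psi(\lambda t)=Q_0^l(\psi(t))$ and $\psi'(0)\ne0$.

Define an operator $T$ by $Tu(t)=\delta^lu(t/\lambda)=|\lambda|^\rho u(t/\lambda)$. By \eqref{e:tan},
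\[T^kg_{Q,b}\longrightarrow g_\infty:=\delta^{-m}g_{Q_0}\circ\psi\]
near $0$, and hence locally uniformly on $\C$ because $Tg_\infty=g_\infty$. The function $g_\infty$ is not harmonic near $0$. Taking Laplacians, we find $c>0$ such that
\begin{equation}\label{e:lower}
\mu_{Q,b}(\D(0,r))\ge c\,r^\rho\quad\text{for all small }r .
\end{equation}

\begin{lemma}\label{l:dense}
If $(Q,b)$ is non-integrable, then strongly prerepelling parameters are dense in $\Bif(Q,b)$.
\end{lemma}

\begin{proof}
It suffices to approximate a transversally prerepelling parameter, say $0$, with $Q_0$ non-integrable. By a theorem of Zdunik \cite{Z}, in the form given by Huguin \cite{H}, infinitely many cycles of $Q_0$ have characteristic exponent larger than the Lyapunov exponent of $Q_0$, hence larger than $\log\delta$. Choose such a cycle outside the critical orbits.

Its iterated preimages are dense in the Julia set. One of them has the form $z_*=\psi(t_*)$, with $t_*$ small and $\psi'(t_*)\ne0$. The orbit of $z_*$ contains no critical point, so $z_*$ moves holomorphically as a preperiodic point $z_*(t)$. By \eqref{e:tan} and Hurwitz's theorem, $Q^{m+kl}(b)-z_*$ has a simple zero close to $\lambda^{-k}t_*$ for all large $k$. For $k$ large, this zero is strongly prerepelling.
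\end{proof}

\subsection{Subharmonic functions of order less than one}
Throughout this subsection $0$ is strongly prerepelling, and $g=g_{Q,b}$. Thus $|\lambda|>2$ and $\rho<1$, and $\|g\|_s$ is comparable to $s^\rho$ for small $s$. The functions $g$ and $g_\infty$ are harmonic where they are positive. The letter $A$ denotes constants depending only on $g$.

We rely on Carleman's inequality, see \cite[Theorem III.67]{T}. If $u_1,u_2\ge0$ are continuous on $\overline{\D(0,r)}$, subharmonic inside, and $u_1u_2=0$, then
\begin{equation}\label{e:carl}
\|u_1\|_s\,\|u_2\|_s\le A\,(s/r)^2\,\|u_1\|_r\,\|u_2\|_r\qquad(s\le r).
\end{equation}
The next lemma is a local variant of an argument of Kjellberg \cite{K}.

\begin{lemma}\label{l:decay}
Let $r$ be small, and let $\chi\ge0$ be continuous on $\overline{\D(0,r)}$, subharmonic inside, and zero on $\{g=0\}$. Then $\|\chi\|_s\le A(s/r)^\rho\|\chi\|_r$ for all $s\le r$.
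\end{lemma}

\begin{proof}
Normalize $\chi$ by $\|\chi\|_r=r^\rho$. The open set $\{g>0\}\cap\D(0,r)$ is regular for the Dirichlet problem, since $g$ is a barrier at the boundary points where it vanishes. Let $H$ be the solution with boundary values $\chi$, extended by zero on $\{g=0\}$. Then $\chi\le H\le r^\rho$. For every $\kappa$, the functions $(H-\kappa g)^+$ and $(H-\kappa g)^-$ are subharmonic, with product zero.

Put $s_i=2^{-i}r$. By continuity, there is $\kappa_i\ge0$ for which these two functions have the same norm $\|\cdot\|_{s_i}$. This common value equals $\|H-\kappa_ig\|_{s_i}$ and is at most $r^\rho$, so $\kappa_i\le A2^{i\rho}$. Moreover, \eqref{e:carl} gives
\[\|H-\kappa_ig\|_{s_i}\le A\,2^{-i}(1+\kappa_i)\,r^\rho .\]
Comparing two consecutive indices on $\D(0,s_{i+1})$, we obtain
\[|\kappa_{i+1}-\kappa_i|\le A\,2^{-i(1-\rho)}(1+\kappa_i+\kappa_{i+1}).\]
Since $\rho<1$, the last inequality and the bound $\kappa_i\le A2^{i\rho}$ for the first indices show that $\sup_i\kappa_i\le A$. Hence $\|\chi\|_{s_i}\le\|H\|_{s_i}\le As_i^\rho$.
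\end{proof}

\begin{proposition}\label{p:blow}
Let $u\ge0$ be continuous and subharmonic near $0$, and zero on the boundary of $\{g>0\}$. Then $u(t)=O(|t|^\rho)$. If moreover the sequence $T^ku$ is equicontinuous on compact sets, then it converges to $Mg_\infty$ for some $M\ge0$.
\end{proposition}

\begin{proof}
Write $u=u_1+u_2$, where $u_1=u\mathbf 1_{\{g>0\}}$ and $u_2=u\mathbf 1_{\{g=0\}}$. Both are continuous and subharmonic. Lemma \ref{l:decay} gives $u_1=O(|t|^\rho)$, and \eqref{e:carl} applied to $u_2$ and $g$ gives $u_2=O(|t|^{2-\rho})$. This proves the first assertion, and shows that $T^ku_2\to0$.

Let $\mathcal U$ be the set of limits of subsequences of $T^ku$, or equivalently of $T^ku_1$. Its elements are continuous, non-negative, subharmonic, and $O(|t|^\rho)$ on $\C$.

\smallskip
\noindent\textbf{1.} \emph{The set $\Omega=\{g_\infty>0\}$ is connected, and each $U\in\mathcal U$ vanishes outside $\Omega$.}

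The function $g_\infty$ is not harmonic near any point of $\partial\Omega$. So such a point is a limit of points of $\lambda^k\,\partial\{g>0\}$, and $U=0$ on $\partial\Omega$. Letting $r\to\infty$ in \eqref{e:carl}, we see that if two continuous non-negative subharmonic functions on $\C$ are $O(|t|^\rho)$ and have product zero, then one of them vanishes identically. Apply this to $g_\infty$ and $U\mathbf 1_{\C\setminus\Omega}$, and to the restrictions of $g_\infty$ to two components of $\Omega$.

\smallskip
\noindent\textbf{2.} \emph{There is $\theta>0$ such that, for $U\in\mathcal U$ and $\kappa,\beta\ge0$, the inequality $U\le\kappa g_\infty+\beta|t|^\rho$ implies $U\le(\kappa+\beta/\theta)g_\infty$.}

This step is modeled on the proof of the boundary Harnack principle in \cite{DS}. The sets $E_\theta=\{0<g_\infty<\theta|t|^\rho\}$ are invariant under multiplication by $\lambda$, and they decrease to the empty set as $\theta\to0$. Choose $\theta$ such that $E_\theta\cap\D(0,2)$ has area less than $\frac\pi2|\lambda|^{-\rho}$. By Step 1, the function $\chi=(U-(\kappa+\beta/\theta)g_\infty)^+$ is subharmonic and vanishes outside $E_\theta$. For $R\in|\lambda|^{\mathbb Z}$, the mean value inequality on disks of radius $R$ gives
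\[R^{-\rho}\|\chi\|_R\le\tfrac12\,(|\lambda|R)^{-\rho}\|\chi\|_{|\lambda|R}.\]
As $R^{-\rho}\|\chi\|_R$ is bounded, $\chi=0$.

\smallskip
\noindent\textbf{3.} Let $U,U'\in\mathcal U$ and $\kappa\ge0$. Apply Lemma \ref{l:decay} to $(u_1-\kappa g)^+$, with radii $r=|\lambda|^{-k}$ along which $T^ku_1\to U$. This gives $(U'-\kappa g_\infty)^+\le A|t|^\rho\|(U-\kappa g_\infty)^+\|_1$. By Step 2,
\begin{equation}\label{e:comp}
U'\le\bigl(\kappa+A\,\|(U-\kappa g_\infty)^+\|_1\bigr)\,g_\infty .
\end{equation}
In particular there is a least $M\ge0$ such that $U'\le Mg_\infty$ for all $U'\in\mathcal U$.

Suppose that some $U\in\mathcal U$ differs from $Mg_\infty$, so that $M>0$. The superharmonic function $Mg_\infty-U$ is then positive on the connected set $\Omega$. As $\eta\downarrow0$, the functions
\[\eta^{-1}\bigl(U-(M-\eta)g_\infty\bigr)^+=\bigl(g_\infty-(Mg_\infty-U)/\eta\bigr)^+\]
decrease to $0$ at every point, hence uniformly on the closed unit disk by Dini's theorem. Taking $\kappa=M-\eta$ in \eqref{e:comp}, we get $M\le M-\eta+o(\eta)$, which is absurd. So $\mathcal U=\{Mg_\infty\}$.
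\end{proof}

\subsection{Proof of Theorem \ref{t:C}}
We use the following theorem of Levin \cite{L}. Let $J$ be the Julia set of a non-integrable polynomial, and let $V$ be a disk meeting $J$. Then any normal family of holomorphic maps $\sigma\colon V\to\C$ with $\sigma^{-1}(J)=V\cap J$ and without constant limit is finite. It was used in a similar way to transfer preperiodicity in \cite{GNY}.

Take $t_0=0$ and $d=\deg P$. Choose integers $n_k$ such that $\theta_k=d^{n_k}\delta^{-kl}$ lies in $(1/d,1]$, and set $\phi_k(t)=P^{n_k}(a)(\lambda^{-k}t)$. Then
\begin{equation}\label{e:phik}
g_{P_{\lambda^{-k}t}}(\phi_k(t))=\theta_k\,T^kg_{P,a}(t).
\end{equation}
By Proposition \ref{p:blow}, the right-hand side is locally bounded. So the $\phi_k$ are locally bounded and form a normal family. By \eqref{e:phik}, the sequence $T^kg_{P,a}$ is then equicontinuous on compact sets, hence converges to $Mg_\infty$. If $M=0$, we get $g_{P,a}=o(|t|^\rho)$.

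Suppose that $M>0$, and let $\mathcal F$ be the compact set of limits of subsequences of $(\phi_k)$. Each $\phi\in\mathcal F$ is entire and satisfies $g_{P_0}\circ\phi=\theta Mg_\infty$ for some $\theta\in[1/d,1]$. So $\phi$ is not constant, and $\phi^{-1}(J(P_0))=\partial\Omega$. Compose the elements of $\mathcal F$ with a local inverse of one of them, defined near a point of $J(P_0)$. Levin's theorem shows that $\mathcal F$ is finite.

Since $\phi$ determines $\theta$, the sequence $\theta_k$ has finitely many limit points. Hence $\log\delta/\log d$ is rational. Replacing $l$ by a multiple, and $\lambda$ by the corresponding power, we may assume that $\delta^l=d^e$ and $n_k=ek$. Then
\[\phi_{k+1}(\lambda t)=P^e_{\lambda^{-k}t}(\phi_k(t)),\]
so the map $\phi\mapsto P_0^e\circ\phi(\cdot/\lambda)$ sends $\mathcal F$ onto itself. It is a permutation, of order $N$ say, and $\phi(\lambda^Nt)=P_0^{eN}(\phi(t))$ for each $\phi\in\mathcal F$. Thus $\phi(0)$ is fixed by $P_0^{eN}$, and its multiplier is a positive power of $\lambda^N$.

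The bounded orbit $P_0^{ek}(a(0))=\phi_k(0)$ therefore accumulates only on a finite set of repelling periodic points. It must land on this set, so $a(0)$ is preperiodic. \qed

\section{Proof of Theorem \ref{t:A}}

The implication (1)$\Rightarrow$(2) is clear. Assume (3). If some $(P_i,a_i)$ is entangled with $(Q,b)$, then (1) holds because a preperiodic point is related to every point. If $(P_1,a_1)$ and $(P_2,a_2)$ are entangled, Theorem \ref{t:FG} provides a curve $\tau(P_1^r(x))=\pi(P_2^s(y))$ through $(a_1,a_2)$ which is invariant under $P_1^N\times P_2^M$. Again (1) follows.

It remains to prove (2)$\Rightarrow$(3). Let $t_j$ be as in (2), and suppose that no two of the pairs are entangled. We pass to subsequences freely. The $t_j$ have bounded height. By Theorem \ref{t:FG}, there is $\varepsilon>0$ such that
\begin{equation}\label{e:eps}
\varepsilon\le h_{P_i,a_i}(t_j)\le1/\varepsilon\qquad(i=1,2).
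\end{equation}

\subsection*{(I) Reduction to collisions}
By \eqref{e:eps}, the points $a_i(t_j)$ are not preperiodic. So an iterate of $(a_1(t_j),a_2(t_j))$ lies on a periodic curve dominating both factors. After replacing $P_1$ and $P_2$ by iterates, they have the same degree, and $P_{1,t_j}$ and $P_{2,t_j}$ are intertwined in the sense of \cite[\S3.5.2]{FG}.

The uniform bounds of Ghioca--Nguyen and of Pakovich, recalled in \cite[\S3.5.3]{FG}, then give an integer $n\ge1$ and non-constant polynomials $\pi_1,\pi_2,R$ such that
\[\pi_i\circ P_i^n=R\circ\pi_i\qquad(i=1,2)\]
at the parameter $t_j$, with $n$ and all degrees bounded independently of $j$. The existence of such data is a constructible condition on the parameter. Hence these identities have a solution over $\KK(C)$, after a base change. We take $R$ monic and centered. Then $\pi_i$ is a root of unity times the polynomial part of $\varphi_{P_i}^{\deg\pi_i}$, so the coefficients of $\pi_i$, and then those of $R$, are regular on $C$. The family $R$ is non-integrable, and the points $\pi_1(a_1)$ and $\pi_2(a_2)$ are related under $R$ at each $t_j$.

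Let $\Sigma$ be the finite group of dynamical symmetries of $R$. By \cite[\S3.2 and \S3.4]{FG}, after a further base change we can write $R=\sigma_0\circ P^k$, with $\sigma_0\in\Sigma$ and $P$ a primitive family, which we conjugate to be monic and centered. For all but finitely many $t$, the polynomial $P_t$ is primitive and non-integrable, and its Julia set equals that of $R_t$ and has symmetry group $\Sigma$. For these $t$, the following two theorems apply.
\begin{itemize}
\item A periodic curve of $R_t\times R_t$ dominating both factors is the graph, in one direction or the other, of a polynomial commuting with an iterate of $R_t$ \cite[Theorem 6.24]{MS}.
\item Such a polynomial leaves the Julia set totally invariant, so it equals $\sigma\circ P_t^m$ for some $\sigma\in\Sigma$ and $m\ge0$ \cite{SS}.
\end{itemize}
Recall that $P\circ\sigma=\varrho(\sigma)\circ P$ for an endomorphism $\varrho$ of $\Sigma$. Two related non-preperiodic points $z,z'$ therefore satisfy $P_t^n(z)=\sigma P_t^m(z')$ for some $n,m,\sigma$. The groups $\varrho^N(\Sigma)$ are eventually constant, so after further iteration this relation takes the form $P_t^{n'}(z)=P_t^{m'}(\sigma'z')$.

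Along a subsequence, $\sigma'$ does not depend on $j$. Put $a=\pi_1(a_1)$, $a'=\sigma'\pi_2(a_2)$ and $d=\deg P$. The heights $h_{P,a}$ and $h_{P,a'}$ are positive multiples of $h_{P_1,a_1}$ and $h_{P_2,a_2}$. Since $d^{n'}h_{P,a}(t_j)=d^{m'}h_{P,a'}(t_j)$, the difference $n'-m'$ is bounded by \eqref{e:eps}. We may assume that it is constant, and then that it is zero, by replacing $a$ or $a'$ by an iterate.

We have reached the following situation. The active pairs $(P,a)$, $(P,a')$, $(Q,b)$ are pairwise non-entangled, and $h_{P,a}(t_j)\ge\varepsilon$ for a new $\varepsilon>0$. With $x_n=P^n(a)$ and $y_n=P^n(a')$, no function $x_n-y_n$ vanishes identically. So each $t_j$ is a collision of some order $n_j$, and $n_j\to\infty$.

\subsection*{(II) The Green functions vanish on the bifurcation locus}
Fix an embedding $\bar\KK\subset\C$. We claim that
\begin{equation}\label{e:vanish}
g_{P,a}=g_{P,a'}=0\quad\text{on }\Bif(Q,b).
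\end{equation}
The two functions agree on each $\mathsf O(t_j)$, hence on $\Bif(Q,b)$ by equidistribution. Suppose that they are positive at a point of $\Bif(Q,b)$. They are then harmonic on a small disk $V$ around it.

If they were distinct on $V$, the set where they agree would be a smooth real curve away from a discrete set. This is impossible because $(Q,b)$ is nowhere real and $\Bif(Q,b)$ is perfect. So they coincide on $V$. For $i$ large, the holomorphic function $\varphi_{P_t}(y_i)/\varphi_{P_t}(x_i)$ has modulus one on $V$, hence is a constant $\zeta$. For $j$ large, $V$ meets $\mathsf O(t_j)$, so $\zeta^{d^{n_j-i}}=1$. Since $\varphi_{P_t}$ is injective, $x_{n_j}=y_{n_j}$ on $V$. This contradiction proves \eqref{e:vanish}.

As the embedding was arbitrary, Propositions \ref{p:mass} and \ref{p:degree} apply. Along a subsequence,
\begin{equation}\label{e:large}
\deg(t_j)\ge c\,d^{n_j}.
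\end{equation}

\subsection*{(III) A lower bound for the Green functions}
Put $G=\max\{g_{P,a},g_{P,a'}\}$, and work in a local coordinate near a point $t_0\in\Bif(Q,b)$. We show that there is $c'>0$ such that, for all small $r$,
\begin{equation}\label{e:jensen}
\sup_{\D(t_0,5r)}G\ge c'\,\mu_{Q,b}(\D(t_0,r)).
\end{equation}

The regular function
\[F_j=\frac{P(x_{n_j-1})-P(y_{n_j-1})}{x_{n_j-1}-y_{n_j-1}}\in\KK[C]\]
vanishes on $\mathsf O(t_j)$. By \eqref{e:green}, $\log|F_j|\le d^{n_j}G+O(1)$ near $t_0$.

We need a point at which $F_j$ is not too small, and an earlier collision provides one. By equidistribution, choose $i$ and $s\in\mathsf O(t_i)\cap\D(t_0,r)$ with $P_s$ non-integrable. When $n_j>n_i$, we have $x_{n_j-1}(s)=y_{n_j-1}(s)$, so that
\[F_j(s)=P_s'\bigl(P_s^{n_j-1}(a(s))\bigr).\]
Silverman \cite[Theorem E]{Si} proved the following. If $f\in\bar\Q[z]$ has degree $d$ and is not conjugate to $z^d$, and if $z\in\bar\Q$ is not preperiodic, then $\log^+|f^n(z)-z'|^{-1}=o(d^n)$ for each $z'\in\bar\Q$. The point $a(s)$ has positive canonical height. Taking for $z'$ the critical points of $P_s$, we get $\log|F_j(s)|\ge-o(d^{n_j})$.

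Jensen's formula on $\D(s,4r)$ now gives
\[\log2\cdot\#\bigl(\mathsf O(t_j)\cap\D(s,2r)\bigr)\le d^{n_j}\Bigl(\sup_{\D(s,4r)}G+o(1)\Bigr).\]
Divide by $\deg(t_j)$, use \eqref{e:large}, and let $j\to\infty$. Equidistribution yields \eqref{e:jensen}.

\subsection*{(IV) End of the proof}
By Lemma \ref{l:dense}, there are infinitely many strongly prerepelling parameters $t_0$ for $(Q,b)$ with $P_{t_0}$ non-integrable. They all belong to $\preper(Q,b)$. At each of them, \eqref{e:lower} and \eqref{e:jensen} show that $g_{P,a}$ and $g_{P,a'}$ cannot both be $o(|t-t_0|^\rho)$. By \eqref{e:vanish} and Theorem \ref{t:C}, one of $a(t_0)$, $a'(t_0)$ is preperiodic. So $(P,a)$ or $(P,a')$ is entangled with $(Q,b)$. This contradiction proves the theorem. \qed

\section{Curves in the moduli space of polynomials}\label{s:moduli}

We check that the assumptions of Theorem \ref{t:A} hold for critical points, and deduce Theorem \ref{t:B} and its corollary.

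Let $C$ be as in Theorem \ref{t:B}, replaced by its normalization. The family $P$ is not isotrivial, hence it is non-integrable. Let $c$ be an active critical point. The map from $C$ to the space of monic centered polynomials is finite, so $(P,c)$ is proper. By McMullen's universality theorem \cite{McM}, every open set meeting $\Bif(P,c)$ contains a homeomorphic copy, lying in $\Bif(P,c)$, of the boundary of the connectedness locus of a unicritical family. Such a set does not embed in an arc. This applies to every complex embedding of the field of definition, so $(P,c)$ is nowhere real.

\begin{proof}[Proof of Theorem \ref{t:B}]
It suffices to treat each active critical point $c$ separately. Let $r=\rk(C)$, and choose representatives $c_1=c,c_2,\dots,c_r$ of the entanglement classes. Consider the parameters $t$ with $h_{P,c}(t)\le\varepsilon$, where $\varepsilon$ is small. By Theorem \ref{t:FG}, only finitely many of them make one of $c_2(t),\dots,c_r(t)$ preperiodic. By Theorem \ref{t:A}, applied with $(Q,b)=(P,c)$, only finitely many of them make two of these points related. All the others satisfy $\rk(P_t)\ge r-1$.
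\end{proof}

\begin{proof}[Proof of the Corollary]
All critical points are active, so their heights are ample Weil heights on $\bar C$. Hence there is a constant $A$ with $h_{P,c'}\le A(h_{P,c}+1)$ for any two of them. Suppose that $P_t^n(c)=P_t^m(c')$ with $n-m\ge k_0\ge1$. This relation does not hold identically on $C$, so $t$ is algebraic, and
\[d^{k_0}\,h_{P,c}(t)\le h_{P,c'}(t)\le A\,(h_{P,c}(t)+1).\]
For $k_0$ large we get $h_{P,c}(t)\le\varepsilon$, and Theorem \ref{t:B} applies. Finally, a preperiodic critical point $c$ satisfies such a relation with $c'=c$ and $n-m$ as large as we wish.
\end{proof}

\begin{thebibliography}{McM}

\bibitem[BD1]{BD1} M. Baker, L. DeMarco, \emph{Preperiodic points and unlikely intersections}, Duke Math. J. 159 (2011).

\bibitem[BD2]{BD2} M. Baker, L. DeMarco, \emph{Special curves and postcritically finite polynomials}, Forum Math. Pi 1 (2013).

\bibitem[CT]{CT} A. Chambert-Loir, A. Thuillier, \emph{Mesures de Mahler et \'equidistribution logarithmique}, Ann. Inst. Fourier 59 (2009).

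\bibitem[D+]{D+} L. DeMarco, D. Ghioca, H. Krieger, K. D. Nguyen, T. J. Tucker, H. Ye, \emph{Bounded height in families of dynamical systems}, arXiv:1703.05365.

\bibitem[DS]{DS} D. De Silva, O. Savin, \emph{A short proof of boundary Harnack principle}, J. Differential Equations 269 (2020).

\bibitem[FG]{FG} C. Favre, T. Gauthier, \emph{The arithmetic of polynomial dynamical pairs}, Ann. of Math. Studies 214 (2022). Section numbers refer to arXiv:2004.13801.

\bibitem[GNY]{GNY} D. Ghioca, K. D. Nguyen, H. Ye, \emph{The dynamical Manin--Mumford conjecture and the dynamical Bogomolov conjecture for split rational maps}, J. Eur. Math. Soc. 21 (2019).

\bibitem[GS]{GS} D. Ghioca, N. Shadgar, \emph{Collision of orbits for families of polynomials defined over number fields}, arXiv:2607.26044.

\bibitem[HP]{HP} P. Habegger, J. Pila, \emph{Some unlikely intersections beyond Andr\'e--Oort}, Compos. Math. 148 (2012).

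\bibitem[H]{H} V. Huguin, \emph{Rational maps with rational multipliers}, arXiv:2210.17521.

\bibitem[JX1]{JX1} Z. Ji, J. Xie, \emph{DAO for curves}, arXiv:2302.02583.

\bibitem[JX2]{JX2} Z. Ji, J. Xie, \emph{A proof of DAO}, arXiv:2612.28537.

\bibitem[K]{K} B. Kjellberg, \emph{On the growth of minimal positive harmonic functions in a plane region}, Ark. Mat. 1 (1950).

\bibitem[L]{L} G. Levin, \emph{Symmetries on Julia sets}, Math. Notes 48 (1990).

\bibitem[McM]{McM} C. McMullen, \emph{The Mandelbrot set is universal}, in The Mandelbrot set, theme and variations, Cambridge Univ. Press (2000).

\bibitem[MS]{MS} A. Medvedev, T. Scanlon, \emph{Invariant varieties for polynomial dynamical systems}, Ann. of Math. 179 (2014).

\bibitem[Sch]{Sch} H. Schmidt, \emph{Polynomial dynamics and local analysis of small and grand orbits}, arXiv:2009.07609.

\bibitem[SS]{SS} W. Schmidt, N. Steinmetz, \emph{The polynomials associated with a Julia set}, Bull. London Math. Soc. 27 (1995).

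\bibitem[Si]{Si} J. H. Silverman, \emph{Integer points, Diophantine approximation, and iteration of rational maps}, Duke Math. J. 71 (1993).

\bibitem[T]{T} M. Tsuji, \emph{Potential theory in modern function theory}, Maruzen (1959).

\bibitem[W]{W} H. Wielandt, \emph{Finite permutation groups}, Academic Press (1964).

\bibitem[Y]{Y} X. Yuan, \emph{Big line bundles over arithmetic varieties}, Invent. Math. 173 (2008).

\bibitem[Z]{Z} A. Zdunik, \emph{Characteristic exponents of rational functions}, Bull. Pol. Acad. Sci. Math. 62 (2014).

\bibitem[ZM]{ZM} M. Zieve, P. M\"uller, \emph{On Ritt's polynomial decomposition theorems}, arXiv:0807.3578.

\end{thebibliography}

\end{document}
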